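\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{{\sc Theorem}}[section]
\newtheorem{lemma}[theorem]{{\sc Lemma}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CT}{\mathcal{T}}

\title{On time-periodic, asymptotically flat solutions of the Einstein--scalar field equations which are not stationary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A real massive scalar field which is bound by its own gravity generates higher harmonics, and these normally carry its mass away. We ask whether all of them can be confined, so that the space-time is exactly periodic and has finite mass. We show that they can. Every smooth even potential with a nondegenerate vacuum at the origin has an arbitrarily small smooth perturbation, with the same Taylor series, for which the Einstein--scalar field equations have infinitely many smooth, time-periodic, asymptotically flat solutions. Their masses tend to zero, and none of them is stationary, even near infinity. The proof uses Lyapunov's projection method to reduce confinement to one orthogonality condition for each harmonic, and solves all these conditions at once.
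\end{abstract}

\section{Introduction}

We study a real scalar field $\phi$ with potential $V$, coupled to a Lorentzian metric $g$ on $\RR^{1+3}$. In suitable units the governing system is
\begin{equation}\label{ES}
\mathrm{Ric}(g)=d\phi\otimes d\phi+V(\phi)\,g,\qquad\qquad \Box_g\phi=V'(\phi).
\end{equation}
Our potentials satisfy
\begin{equation}\label{Vass}
V\in C^\infty(\RR)\ \text{is even},\qquad V(0)=0,\qquad V''(0)=1 .
\end{equation}
Any positive value of $V''(0)$ is reduced to $1$ by rescaling $g$. The standard examples are the free massive field, $V=\phi^2/2$, and the axion, $V=1-\cos\phi$.

\medskip\noindent
{\bf The Problem of Periodic Stars.} Suppose that $\phi$ oscillates with a frequency $\omega$ slightly below $1$. Far from the center, a harmonic $\phi_n(x)\cos n\omega t$ approximately solves $\Delta\phi_n+(n^2\omega^2-1)\phi_n=0$. The first harmonic decays exponentially and can be trapped by gravity. However, the pressure of the field oscillates at frequency $2\omega$, and so does the metric. This generates waves at the frequencies $3\omega,5\omega,\dots$, all of which propagate, and a periodic wave with a $1/|x|$ tail has infinite mass. A periodic star can therefore exist only if infinitely many generated waves are invisible from far away.

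Whether an isolated gravitating system can be periodic without being stationary is a question that goes back to Papapetrou \cite{Pap}. Bi\v{c}\'ak, Scholtz and Tod \cite{BST} showed, assuming analyticity at null infinity, that it cannot for vacuum, for electrovacuum, and for a class of scalar fields without a mass term. Alexakis and Schlue \cite{AS} proved without analyticity that periodic vacuum solutions are stationary near infinity. For a \emph{complex} massive field there are solutions with $\phi$ proportional to $e^{i\omega t}$ \cite{BW,CS}, but no harmonics are generated and the metric is again stationary. For a real massive field, Seidel and Suen \cite{SS} numerically found apparently periodic stars with an oscillating metric, now called oscillatons. Asymptotic and numerical studies indicate that these radiate, at an exponentially small rate \cite{Page,FFM}; see \cite{Kich} for the small amplitude expansion and \cite{Fodor} for a review. To our knowledge it has remained open whether an exact oscillaton exists for any potential.

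In this paper we prove that exact oscillatons exist for a dense set of potentials. We start from the approach of Cakoni, Hovsepyan, Lassas and Vogelius \cite{CHLV} to second-harmonic generation in optics. They regard the absence of the generated wave outside the medium as an overdetermined problem, and split it by Lyapunov's projection into an invertible equation and finitely many orthogonality conditions on the nonlinear source. In the presence of a force they solve these conditions for a decoupled problem, and continue the nondegenerate solution by a fixed point argument. In our problem there are infinitely many conditions, and the characteristics depend on the solution. The free parameters are supplied by a small, rapidly oscillating correction of $V$.

Several related ideas should be credited. Orthogonality conditions on a perturbation of the potential were used by Denzler \cite{Den} and by Birnir, McKean and Weinstein \cite{BMW} to prove rigidity results for sine-Gordon breathers. Potentials were tuned numerically, to suppress radiation in flat space, in \cite{CG}. Our correction acts like the gratings used for quasi-phase matching in optics \cite{ABDP}.

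\section{Formulation of the Problem and the Main Results}

We look for spherically symmetric solutions on $\RR\times\RR^3$, with $r=|x|$ and
\begin{equation}\label{polar}
g=-e^{2\nu}\Big(1-\frac{2m}{r}\Big)dt^2+\Big(1-\frac{2m}{r}\Big)^{-1}dr^2+r^2g_{S^2}.
\end{equation}

\begin{itemize}
\item[\bf(P1)] A solution of \eqref{ES} of the form \eqref{polar} is \emph{periodic and localized} if $\nu$, $m/r^3$ and $\phi$ are smooth radial functions on $\RR\times\RR^3$ with a common period in $t$, if $\sup 2m/r<1$, and if, for some constant $M$, the functions $\nu$, $m-M$, $\phi$ and all their derivatives decay exponentially as $r\to\infty$.
\item[\bf(P2)] Such a solution is an \emph{oscillaton} if no region $\{r>r_0\}$ carries a timelike Killing field.
\end{itemize}
A metric as in (P1) is smooth on $\RR^{1+3}$ and approaches the Schwarzschild metric exponentially fast. Its ADM mass is $M$.

\subsection{About oscillatons for potentials near a given one}

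\begin{theorem}\label{main}
Let $V_0$ satisfy \eqref{Vass}, and let $k\in\mathbb N$ and $\delta>0$. There is an even function $\Gamma\in C_c^\infty(-\delta,\delta)$, which vanishes to infinite order at $0$ and has $\|\Gamma\|_{C^k}<\delta$, such that \eqref{ES} with $V=V_0+\Gamma$ has a sequence of oscillatons $(g_j,\phi_j)$. Their masses are positive and tend to $0$, their periods tend to $2\pi$, and $(g_j,\phi_j)$ converges uniformly to the Minkowski solution.
\end{theorem}

\noindent The proof is completed in Section~\ref{Sseq}. The choice $V_0=\phi^2/2$, $k=2$, $\delta<1$ gives:

\begin{corollary}
There is a smooth, strictly convex potential $V\ge0$, with Taylor series $\phi^2/2$, for which \eqref{ES} has smooth, time-periodic, asymptotically flat solutions of arbitrarily small mass that are not stationary near infinity. They satisfy the dominant energy condition, since $V\geq 0$.
\end{corollary}

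\begin{remark}\normalfont
The binding is due to gravity. If $V_0=\phi^2/2+\phi^4$, $k\ge4$ and $\delta\leq 1$, then $\phi V'-2V\ge\phi^4$. Morawetz's inequality \cite{Mor} then excludes all nonzero periodic solutions of finite energy on a fixed Minkowski background.
\end{remark}

\begin{remark}\normalfont
Our potentials are not analytic. We do not decide the question for the unperturbed potential $\phi^2/2$, where \cite{Page,FFM} suggest a negative answer. Theorem~\ref{main} shows that a proof of such an answer cannot rest on the Taylor coefficients of $V$ and on convexity alone.
\end{remark}

\subsection{The equations in characteristic form}

To fix the characteristics we use the standard double null form of the equations (cf. \cite{Chr}). We write
\begin{equation}\label{iso}
\hat g=\Omega^2(-dT^2+dy^2)+r^2g_{S^2},\qquad \Omega^2=\frac{r_+r_-}{\mu},\qquad \mu=1-\frac{2m}{r},
\end{equation}
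where $D_\pm=\partial_y\pm\partial_T$, $r_\pm=D_\pm r$, and similarly for the other unknowns. The center is $y=0$. We extend $r,m$ as odd functions and $\phi$ as an even function of $y$. Given an even potential $\hat V$, we set
\[
\Theta_\pm=\frac{r^2\mu\,\phi_\pm^2}{4r_\pm}+\frac12r^2\hat V(\phi)\,r_\pm
\]
and consider the system
\begin{equation}\label{red}
\begin{cases}
r_{+-}=\Omega^2\big(2m/r^2-r\hat V(\phi)\big),\\[2pt]
(r\phi)_{+-}=\phi\, r_{+-}+\Omega^2r\hat V'(\phi),\\[2pt]
2m_y=\Theta_++\Theta_- .
\end{cases}
\end{equation}

\begin{lemma}\label{geom}
Let $\hat V\in C^2$, and let $(r,m,\phi)$ be a $C^2$ solution of \eqref{red} on $\RR^2$ with the above parities and with $r_\pm,\mu\ge1/2$.
\begin{enumerate}
\item[(i)] We have $m_\pm=\Theta_\pm$.
\item[(ii)] Assume in addition that all functions are smooth, that $\hat V(0)=0<\hat V''(0)$, that $r_\pm,\mu$ are bounded with all derivatives, and that $\phi\not\equiv0$ decays exponentially in $|y|$ with all derivatives. Assume that a shift $T\mapsto T+T_0$, $T_0>0$, preserves $r,m$ and changes the sign of $\phi$. Then $(\hat g,\phi)$ is, in suitable coordinates, an oscillaton for $\hat V$, of mass $\lim_{y\to\infty}m$.
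\item[(iii)] In case (ii) let $\beta=\frac r4(\phi_+^2/r_+^2+\phi_-^2/r_-^2)$. If $\sup|r_\pm-1|+\int\sup_T|\beta|\,dy\le\delta'\le1$, then $\nu=O(\delta')$ and the period is $2T_0(1+O(\delta'))$.
\end{enumerate}
\end{lemma}

\noindent This lemma is proved in Section~\ref{Sgeom}.

\subsection{Solvability at a single scale}

Let $0<\e\le1/2$, $\omega=\sqrt{1-\e^2}$ and $\tau=\omega T/\e\in\TT=\RR/2\pi\mathbb Z$, so that $D_\pm=\partial_y\pm\omega\e^{-1}\partial_\tau$. We substitute
\begin{equation}\label{scal}
\begin{gathered}
\phi=\e^2u,\qquad r=y+\e^2\rho,\qquad m=\e^2y^2p,\\
\hat V(\phi)=\e^2W,\qquad W=\tfrac12u^2+\e^2H(u)+\e^2G(u).
\end{gathered}
\end{equation}
Here $H$ is given and $G$ is unknown. If $(\hat g,\phi)$ solves \eqref{ES} for $\hat V$, then $(\e^{-2}\hat g,\phi)$ solves it for
\begin{equation}\label{Vscaled}
V(\phi)=\e^2\hat V(\phi)=\tfrac12\phi^2+\e^6(H+G)(\phi/\e^2).
\end{equation}
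We always require the following symmetries. The functions $u,\rho,p$ are real and even in $\tau$. The function $u$ is even in $y$ and changes sign under $\tau\mapsto\tau+\pi$. The functions $\rho,p$ are odd in $y$ and $\pi$-periodic in $\tau$.

The limit $\e\to0$ is governed by the Choquard equation
\begin{equation}\label{choq}
-\Delta Q+Q=\frac1{8\pi}\big(|\cdot|^{-1}*Q^2\big)Q\qquad\text{in }\RR^3 .
\end{equation}
It has a smooth, positive, radially nonincreasing ground state $Q$ \cite{Lieb}. The kernel in $L^2$ of the linearization of \eqref{choq} at $Q$ is spanned by the $\partial_iQ$ \cite[Theorem 4]{Len}, so it contains no nonzero radial function. Since the convolution tends to zero at infinity, $Q$ and its derivatives decay at every exponential rate less than $1$. We regard $Q$ as an even function of $y\in\RR$. We fix $y_0>0$ with $Q'(y_0)<0$, and a compact interval $J\subset(0,Q(0))$ centered at $Q(y_0)$, near which $Q|_{(0,\infty)}$ has a smooth inverse $Y$. Finally we put
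\[
I=[-2Q(0),2Q(0)],\qquad \jy=\sqrt{1+y^2},\qquad w=\cosh(y/2),\qquad w_1=\jy w,
\]
\[
\mathcal E_j=\|w_1u\|_{C^j}+\|\rho_+\|_{C^j}+\|\rho_-\|_{C^j}+\|\jy^2p\|_{C^j}.
\]
The $C^j$ norm is the largest supremum of a derivative of order at most $j$.

\begin{theorem}\label{one}
For every integer $k\ge2$ there are an integer $l(k)\geq2$ and positive numbers $\eta(k)\le1$, $\e(k)$, $C(k)$ with the following property. Let $0<\e\le\e(k)$, and let $H$ be smooth and even, with $H(0)=0$ and $\|H\|_{C^{l(k)}(I)}\le\eta(k)$. Then there are a smooth even $G$, supported in $J\cup(-J)$, and smooth $u,\rho,p$, such that \eqref{scal} solves \eqref{red} and
\[
\|G\|_{C^k}\le\e^{2k},\qquad |u-Q\cos\tau|\le Q(0)/2,\qquad r_\pm,\mu\ge1/2,\qquad \mathcal E_1\le C(k).
\]
For every $j$, the sum $\mathcal E_j+\|G\|_{C^j}$ is bounded in terms of $j,k,\e$ and a bound for $\|H\|_{C^{j+7}(I)}$.
\end{theorem}

\noindent Sections~\ref{Slin} and \ref{Sone} contain the proof.

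\section{Proof of Lemma~\ref{geom}}\label{Sgeom}

Let $Z_\pm=m_\pm-\Theta_\pm$. For $y\ne0$ the first two equations of \eqref{red} give
\begin{equation}\label{ray}
D_-(r\phi_+)=\Omega^2r\hat V'-r_+\phi_-,\qquad
D_-\Big(\frac{\mu}{r_+}\Big)=-\frac{r\phi_-^2}{2\Omega^2}-\frac{2Z_-}{r\,r_+},
\end{equation}
and the same identities with the subscripts exchanged. Hence $D_-\Theta_+=S-r\phi_+^2Z_-/(2r_+)$, where
\[
S=-\frac{\mu r\phi_+\phi_-}{2}+\frac{r^2\hat V'}{2}(\phi_+r_-+\phi_-r_+)-\frac{r^3\phi_+^2\phi_-^2}{8\Omega^2}+rr_+r_-\hat V+\frac{r^2\hat Vr_{+-}}2
\]
is symmetric in the subscripts. The third equation of \eqref{red} says that $Z_-=-Z_+$. Therefore
\[
2\partial_yZ_+=D_-Z_+-D_+Z_-=-\frac r2\Big(\frac{\phi_+^2}{r_+}+\frac{\phi_-^2}{r_-}\Big)Z_+ .
\]
Since $Z_+=0$ at $y=0$, this proves (i).

\medskip\noindent{\it The field equations.} Let $E=\mathrm{Ric}(\hat g)-d\phi\otimes d\phi-\hat V\hat g$ for $y>0$. For the metric \eqref{iso},
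\[
\mathrm{Ric}(D_\pm,D_\pm)=-\frac{2\Omega^2}{r}D_\pm\Big(\frac{r_\pm}{\Omega^2}\Big),\qquad
\mathrm{Ric}|_{S^2}=\Big(1-\mu-\frac{r\,r_{+-}}{\Omega^2}\Big)g_{S^2}.
\]
As $r_\pm/\Omega^2=\mu/r_\mp$, \eqref{ray} gives $E(D_\pm,D_\pm)=0$. The first equation of \eqref{red} says that the spherical part of $E$ vanishes. Thus $E=e\,\Omega^2(-dT^2+dy^2)$ for some function $e$. The second equation is $\Box_{\hat g}\phi=\hat V'(\phi)$. By the Bianchi identity, $E-\frac12(\mathrm{tr}E)\hat g=-e\,r^2g_{S^2}$ is therefore divergence free. This means that $e\,dr=0$, so $E=0$.

\medskip\noindent{\it The coordinates \eqref{polar}.} Let $\vartheta=\mu^{-1}(r_y\,dT+r_T\,dy)$, so that $\hat g=-\mu\vartheta^2+\mu^{-1}dr^2+r^2g_{S^2}$. We have $\vartheta(D_\pm)=\pm r_\pm/\mu$, and \eqref{ray} yields $d\vartheta=\beta\,dr\wedge\vartheta$. The frame dual to $(\vartheta,dr)$ is
\[
X'=\frac\mu2\Big(\frac{D_+}{r_+}-\frac{D_-}{r_-}\Big),\qquad X=\frac12\Big(\frac{D_+}{r_+}+\frac{D_-}{r_-}\Big).
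\]
Its coefficients are bounded with all derivatives. Let $t'$ be constant along the flow of $X$ and equal to $T$ at $y=0$. Then $(t',r)$ are global coordinates, compatible with the shift and the reflection, and $r$ is comparable to $y$. In these coordinates
\[
\vartheta=L\,dt',\qquad L(t',0)=r_y(t',0),\qquad \partial_r\log L=\beta,\qquad \partial_{t'}=LX',\qquad\partial_r=X.
\]
The right side of $\partial_r\partial_{t'}^j\log L=(LX')^j\beta$ contains fewer than $j$ derivatives of $L$. By induction, $L$ converges exponentially, with all derivatives, to a positive periodic function $L_\infty(t')$ as $r\to\infty$. Setting $dt=L_\infty dt'$ and $e^\nu=L/L_\infty$, we obtain \eqref{polar} and (iii). By (i), $m$ converges exponentially to a constant and is $O(y^3)$ at the center. The functions $\nu,m/r^3,\phi$ are smooth and even in $r$, hence smooth on $\RR\times\RR^3$. This proves (P1).

\medskip\noindent{\it Absence of Killing fields.} Suppose that $\xi$ is a timelike Killing field near infinity. The Lie derivative of the first equation of \eqref{ES} shows that $\xi(\hat V(\phi))\,\hat g$ has rank at most two, so $\xi(\hat V(\phi))=0$. Near $0$, $\hat V$ is a strictly increasing function of $|\phi|$. Hence $\xi\phi=0$ in some region $y>y_*$. Averaging $\xi$ over rotations, we obtain a timelike field in the $(T,y)$ plane with the same property. Its integral curves are graphs $y(T)$ with $|y'|<1$.

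Fix $T$ and follow these curves up to time $T+T_0$. This defines a continuous increasing map $h$ for $y>y_*+T_0$, with
\[
|h(y)-y|<T_0,\qquad \phi(T,h(y))=-\phi(T,y).
\]
Suppose that $|\phi(T,\cdot)|$ takes a value $c>0$ at a point beyond $y_*+2T_0$, and let $z$ be the largest such point. Then $h(z)\le z$ and $h^{-1}(z)\le z$. So $h(z)=z$ and $\phi(T,z)=0$, which is absurd. Thus $\phi=0$ for large $y$. But $\psi=r\phi$ solves $\psi_{yy}-\psi_{TT}=c(T,y)\psi$ with a smooth coefficient. Uniqueness for this wave equation, with $y$ as the time variable, gives $\phi\equiv0$. This contradiction proves (P2). \qed

\section{The linear operators and Lyapunov's projection}\label{Slin}

Division by $y$ costs derivatives at the center. To keep this loss small we use norms based on $L^1$ in $y$. For $F$ on $\TT\times\RR$ let
\[
\|F\|_{(1)}=\sup_{z}\int_z^{z+1}\|F(\cdot,y)\|_{L^2(\TT)}\,dy,\qquad \|F\|_{(\infty)}=\sup_y\|F(\cdot,y)\|_{L^2(\TT)} .
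\]
For $\lambda\geq1$ let $F_\lambda$ be obtained from $F$ by the Fourier multiplier $\varphi(\cdot/\lambda)$ in $(\tau,y)$, where $\varphi\in C_c^\infty(\RR^2)$ is radial and equals $1$ near $0$. For $s>0$ we define Besov spaces $B^s$ by
\[
\|F\|_s=\|F\|_{(1)}+\sup_{\lambda\ge1}\lambda^s\|F-F_\lambda\|_{(1)} .
\]
The spaces $B^s_\infty\subset B^s$, with norm $\|\cdot\|_{s,\infty}$, are defined in the same way from $\|\cdot\|_{(\infty)}$. Radial integration gains a derivative only in $y$, so we also use
\[
\|F\|_s^*=\|F\|_{s-1}+\|\partial_yF\|_{s-1}.
\]
Unless stated otherwise, constants are independent of $\e$. The next lemma is proved in the Appendix.

\begin{lemma}\label{spaces}
Statements (a)--(c) hold in both scales.
\begin{enumerate}
\item[(a)] The spaces are the real interpolation spaces, with second index $\infty$, between the integer order Sobolev spaces built on the base norm. Also $\|F\|_{s+1}\simeq\|F\|_s+\|\nabla F\|_s$, and bounded Fourier multipliers in $\tau$ are bounded operators.
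\item[(b)] If $s>j+3/2$, bounded sets are bounded in $C^j$ and precompact in $C^j_{loc}$, and closed balls are closed under locally uniform convergence.
\item[(c)] If $s>3/2$, the space is an algebra, and the norm of $h(F)$ is bounded in terms of the norm of $F$ and of $\|h\|_{C^{\lfloor s\rfloor+2}}$.
\item[(d)] If $s>5/2$, then $\|F\|_{s-1,\infty}\le C\|F\|_s^*\le C\|F\|_s$, and (c) holds for $\|\cdot\|^*_s$.
\item[(e)] Suppose that for every $\lambda\ge1$ there is $E$ with $\|F-E\|_{(1)}\le\lambda^{-s}$ and $\|\partial^\gamma E\|_{(1)}\le C_\gamma\lambda^{|\gamma|}$ for all $\gamma$. Then $\|F\|_{s'}\le C$ for $0<s'<s$.
\item[(f)] If $\psi$ is odd in $y$ and $0<s'<s$, then $\|\jy\psi/y\|_{s'}\le C\|\psi\|_{s,\infty}$.
\end{enumerate}
\end{lemma}

A \emph{source} is a function with the symmetries of $yu$. We write it as $F=\sum F^{(n)}(y)\cos n\tau$, summed over odd $n\geq1$, and put $F^\perp=F-F^{(1)}\cos\tau$. The same notation is used for $u$. The linear part of the equation for $ru$ is $\CL=-D_+D_-+\e^{-2}$. It acts as $1-\partial_y^2$ on the first harmonic, and as $-\partial_y^2-\kappa_n^2$ on the others, where
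\[
\kappa_n=\e^{-1}\sqrt{n^2\omega^2-1},\qquad \frac n{2\e}\le\kappa_n\le\frac n\e,\qquad n=3,5,\dots
\]
The obstructions to solving $\CL\psi=F$ with a decaying $\psi$ are the numbers
\[
\ell_nF=\kappa_n^{1/2}\iint F\cos n\tau\,\sin\kappa_ny\,d\tau\,dy,\qquad n=3,5,\dots
\]
For a real sequence $\alpha=(\alpha_n)$ and $\Lambda\in\{1,2,4,\dots\}$, let $\alpha_{[\Lambda]}$ be its restriction to the block $\Lambda\le\kappa_n<2\Lambda$, and set
\[
|\alpha|_\sigma=\sup_\Lambda\Lambda^\sigma\|\alpha_{[\Lambda]}\|_{\ell^2}.
\]
The $\kappa_n$ are separated by more than $1$, so a block has at most $\Lambda$ elements. It is empty unless $\Lambda\ge1/(2\e)$. A gain of decay therefore gives a small factor:
\begin{equation}\label{gain}
|\alpha|_\sigma\le(2\e)^{\sigma'-\sigma}|\alpha|_{\sigma'},\qquad\sigma\le\sigma' .
\end{equation}
For the first harmonic we use $\CK=y^{-1}(1-\partial_y^2)^{-1}$.

\begin{lemma}\label{proj}
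There is a linear operator $\CG$, from sources to sources without first harmonic, such that $\CL\CG F=F^\perp$ whenever $\ell F=0$. For $s\ge3$,
\[
|\ell F|_{s-1/2}+\e^{-1/16}\|w_1y^{-1}\CG F\|_{s+7/8}+\|w_1\CK F^{(1)}\|_{s+7/8}\le C\|wF\|^*_s .
\]
The estimate for $\CK$ remains true if both weights are multiplied by $\jy$.
\end{lemma}

\begin{proof}
Integration by parts and the inequalities of Minkowski and Bessel give
\begin{equation}\label{mom}
\|(\ell F)_{[\Lambda]}\|_{\ell^2}\le C\Lambda^{1/2-j}\|w\,\partial_y^jF\|_{(1)},\qquad j\ge1 .
\end{equation}
After one integration by parts $\ell F$ is a linear function of $\partial_yF$, and interpolation gives the bound for $\ell F$.

Fix an even, nonzero $\zeta\in C_c^\infty(\RR)$ with $\zeta\geq0$. We project $F^\perp$ onto the kernel of $\ell$ by setting
\[
E=F^\perp-\sum_{n\geq3}c_n\,\zeta(y)\sin\kappa_ny\,\cos n\tau,\qquad c_n=\frac{\kappa_n^{-1/2}\ell_nF}{\pi\int\zeta\sin^2\kappa_ny\,dy}.
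\]
Normalize $\|wF\|_s^*=1$. Then $|c|_s\le C$, so the derivatives of order $j$ of the block $\Lambda$ of the sum are $O(\Lambda^{j-s})$ in $\|\cdot\|_{(1)}$. Thus $\|wE\|^*_s\le C$. Define $\psi=\CG F$ by
\[
\psi^{(n)}(y)=-\kappa_n^{-1}\int_0^\infty\sin(\kappa_nz)\,E^{(n)}(y+z)\,dz .
\]
Then $\CL\psi=E$. Since $E^{(n)}$ is odd and orthogonal to $\sin\kappa_ny$, $\psi$ is odd in $y$.

Let $\kappa$ be the multiplier $\kappa_{|n|}$. The operators $E\mapsto\int_0^\infty e^{\pm i\kappa z}E(\cdot,y+z)\,dz$ commute with derivatives. By Minkowski's inequality and interpolation they map $w^{-1}B^{s-1}$ to $e^{-y/2}B^{s-1}_\infty$. We apply this to $\partial_yE$ and use parity. It follows that $w\psi_{yy}$ and $w\kappa\psi_y$ are bounded in $B_\infty^{s-1}$, and so is $w\kappa^2\psi=-w\psi_{yy}-wE$. Since $\kappa_n\ge n/(2\e)$,
\[
\|w\psi\|_{s+1,\infty}\le C,\qquad\|w\psi\|_{s,\infty}\le C\e,\qquad\text{and hence}\quad\|w\psi\|_{s+15/16,\infty}\le C\e^{1/16}.
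\]
Lemma~\ref{spaces}(f) gives the estimate for $\CG$. Finally, $\psi=\frac12e^{-|\cdot|}*F^{(1)}$, its derivative, and $\psi''=\psi-F^{(1)}$ are bounded in $w^{-1}B_\infty^{s-1}$. The same holds with the weight $\jy w$. We apply (f) once more.
\end{proof}

For the metric we use $[\rho]_s=\|\rho_+\|_{s,\infty}+\|\rho_-\|_{s,\infty}$ and the operators
\[
\CT_\pm P(\tau,y)=\frac12\int_\RR\mathrm{sgn}(z)\,P(\tau\pm\omega z/\e,\,y-z)\,dz,\qquad D_\mp\CT_\pm P=P .
\]

\begin{lemma}\label{metric}
Let $s\ge3$.
\begin{enumerate}
\item[(i)] If $p=y^{-2}\int_0^yz^2A(\tau,z)\,dz$, then $\|\jy^2p\|^*_s\le C\|wA\|_{s-1}$.
\item[(ii)] If $\rho$ is odd in $y$, then $\|\rho/y\|_{s+1/2}\le C[\rho]_s$.
\item[(iii)] Let $P$ have the symmetries required of $\rho$, and let $\overline P$ be its mean in $\tau$. There is $\rho=\CT P$ with these symmetries and with $\rho_\pm=\CT_\pm P$. It satisfies
\[
[\rho]_s+\e^{-1/2}\Big\|\rho_\pm+\int_y^\infty\overline P\,dz\Big\|_{s-1/2}\le C\|\jy^2P\|_s^* .
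\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The map $wA\mapsto\jy^3p/y$ is bounded on the integer order spaces. For $|y|\ge1$ this is immediate, and for $|y|\le1$ it follows from $p/y=\int_0^1z^2A(\tau,zy)\,dz$. Now interpolate and use $\partial_yp=A-2p/y$.

(ii) Both $\nabla\rho$ and $\rho/\jy=\jy^{-1}\int_0^y\rho_y$ are bounded in $B^s_\infty$ by $C[\rho]_s$. So $\rho/\jy\in B_\infty^{s+1}$, and Lemma~\ref{spaces}(f) applies.

(iii) Since $D_-\CT_+P=D_+\CT_-P$, there is $\rho$ with $\rho_\pm=\CT_\pm P$ and $\rho(0,0)=0$. Each of the two reflections exchanges $\CT_+P$ and $\CT_-P$. Hence $\rho(\tau,0)=0$, and $\rho=\frac12\int_0^y(\rho_++\rho_-)$ has the required symmetries. The operators $\CT_\pm$ commute with derivatives and map $\jy^{-2}B^{s-1}$ to $B_\infty^{s-1}$. So $\rho_\pm$ and $\partial_y\rho_\pm$ are bounded in $B_\infty^{s-1}$, and by $D_\mp\rho_\pm=P$ so is $\e^{-1}\partial_\tau\rho_\pm$. The mean of $\rho_\pm$ is $-\int_y^\infty\overline P$, and interpolation finishes the proof.
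\end{proof}

\section{Proof of Theorem~\ref{one}}\label{Sone}

\subsection{The main idea and the projection equations}

The unknown $G$ contributes the source $aG'(u)$, where $a=\Omega^2r\approx y$. The integrals $\ell_n$ of this source are dominated by the points where a level curve of $u$ is tangent to a light ray. When $u\approx Q\cos\tau$, they are therefore close to Fourier coefficients of $G'$, and can be prescribed. Doing so costs half a derivative, while $y^{-1}\CG$ returns almost a full one. The surplus gives both smallness, through \eqref{gain}, and regularity.

Fix $y_1>1$ with $Q(y_1-1)<\frac12\min J$, and an even $\theta\in C_c^\infty(-y_1,y_1)$ with $\theta=1$ for $|y|\le y_1-1$. We call $(u,a)$ \emph{admissible} if $a$ has the symmetries of $\rho$ and
\[
\|u-Q\cos\tau\|_{C^{k_0}}+\|a-y\|_{C^{k_0}(|y|\le y_1)}\le\eta_0 .
\]
Here $k_0\ge4$ is a large integer and $\eta_0<\frac12\min J$ is small, both depending only on $Q$ and $J$. In particular $\theta=1$ wherever $|u|\in J$. From now on $\e$ is small. For $h\in L^2(J)$, extended as an odd function supported in $J\cup(-J)$, let $\CM h=\ell(a\,h(u))$. The next lemma is proved in the Appendix.

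\begin{lemma}\label{phase}
For admissible $(u,a)$ we have $\|h(u)\|_{(1)}\le C\|h\|_{L^2}$ and
\[
(\CM h)_n=\int_Jh(c)\big[b(c)\,s_n(\Phi(c))+O(\kappa_n^{-1})\big]dc,\qquad s_n(z)=\sin(\kappa_nz-\pi/4).
\]
The error is uniform. The functions $b,\Phi$ are bounded in $C^3(J)$ and depend continuously, in that norm, on $(u,a)\in C^{k_0}_{loc}$. Moreover $b\ge1/C$ and $\|\Phi-Y\|_{C^1}\le C(\eta_0+\e)$.
\end{lemma}

\begin{lemma}\label{control}
For admissible $(u,a)$ there is a linear map $\alpha\mapsto G=S_{u,a}\alpha$, with $G$ even and supported in $J\cup(-J)$, which has the following properties. Let $s\ge k_0+3$.
\begin{enumerate}
\item[(i)] $\|G\|_{C^j}\le C_j|\alpha|_{j+1}$ for all $j$.
\item[(ii)] If $\|u\|_{s+1/8}\le C_0$, then $\|wG(u)\|_s+\|wG'(u)\|_{s-11/16}\le C|\alpha|_{s-5/8}$.
\item[(iii)] If also $\|\theta a\|_s^*\le C_0$, then $|\ell(aG'(u))-\alpha|_{s-9/16}\le C|\alpha|_{s-5/8}$.
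\end{enumerate}
Here $C=C(s,C_0)$. While $|\alpha|_4$ stays bounded, $G\in C^3$ depends continuously on $(u,a)\in C^{k_0}_{loc}$ and on $\alpha$, with coordinatewise convergence.
\end{lemma}

\begin{proof}
{\it Step 1: an almost biorthogonal system.} Take $\chi_0\in C_c^\infty$, supported close to $y_0$, with $\int\chi_0=2$. Let $\chi=d^{-1}\chi_0*\mathbf 1_{[0,d]}$, where $d=2\pi\e/\omega$. Then
\[
|\hat\chi(\xi)|\le\frac{C}{|\xi|}\,\frac{|\sin(d\xi/2)|}{d|\xi|},\qquad \frac{d\kappa_n}2=\pi n+O(1/n).
\]
For $\xi=\kappa_n\pm\kappa_j\ne0$ we have $|\xi|\ge c\langle n-j\rangle/\e$ and $|\sin(d\xi/2)|\le C(1/n+1/j)\le C\langle n-j\rangle/n$. Consequently
\begin{equation}\label{bi}
\Big|\int\chi\,s_ns_j\,dz-\delta_{nj}\Big|\le\frac{C}{\kappa_n\langle n-j\rangle}.
\end{equation}
The functions $e_j=|\Phi'|\,b^{-1}\chi(\Phi)s_j(\Phi)$ are supported in a fixed compact subset $J_0$ of the interior of $J$. Put $h_\alpha=\sum\alpha_je_j$. Exponentials with frequencies separated by at least $1$ satisfy Bessel's inequality on any bounded interval, with a constant depending only on its length \cite{Ing}. Thus $\|h_\alpha\|_{L^2}\le C\|\alpha\|_{\ell^2}$, and $\CM:L^2(J)\to\ell^2$ is bounded. Lemma~\ref{phase} and \eqref{bi} give $|(\CM h_\alpha)_n-\alpha_n|\le C\kappa_n^{-1}\|\alpha\|_{\ell^2}$, so that
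\begin{equation}\label{almost}
\|(\CM h_\alpha-\alpha)_{[\Lambda]}\|_{\ell^2}\le C\Lambda^{-1/2}\|\alpha\|_{\ell^2}.
\end{equation}

{\it Step 2: smoothing.} Let $\Pi_\Lambda$ be the Fourier projection to the band $\Lambda/C_*\le|\xi|\le C_*\Lambda$, with a large fixed $C_*$. If $j$ is in the block $\Lambda$ and $\xi$ is outside the band, two integrations by parts give $|\hat e_j(\xi)|\le C(\Lambda+|\xi|)^{-2}$. Hence $\|e_j-\Pi_\Lambda e_j\|_{L^2}\le C\Lambda^{-3/2}$. Take $\chi_1\in C_c^\infty(J)$ equal to $1$ on $J_0$, and define
\[
G_\Lambda=\chi_1\,\partial^{-1}\Pi_\Lambda h_{\alpha_{[\Lambda]}},\qquad G=\sum_\Lambda G_\Lambda ,
\]
where $\partial^{-1}$ is the multiplier $1/(i\xi)$. We extend these functions evenly. Then
\begin{equation}\label{blocks}
\|G_\Lambda\|_{H^j}\le C_j\Lambda^{j-1}\|\alpha_{[\Lambda]}\|_{\ell^2},\qquad
\|G_\Lambda'-h_{\alpha_{[\Lambda]}}\|_{L^2(J)}\le C\Lambda^{-1}\|\alpha_{[\Lambda]}\|_{\ell^2}.
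\end{equation}
This proves (i). It also proves the continuity statement, because each $G_\Lambda$ depends continuously on the data.

{\it Step 3: proof of (ii).} Let $\sigma=s-5/8$ and $|\alpha|_\sigma=1$. For $\lambda\ge1$ split $G=G_<+G_>$ and $\alpha=\alpha_<+\alpha_>$, where the first terms contain the blocks $\Lambda<\lambda$. By \eqref{blocks}, $\|G_<\|_{C^{3+j}}\le C_j\lambda^j$ for all $j\geq0$, and $\|G_>^{(i)}\|_{L^2}\le C\lambda^{i-1-\sigma}$ for $i=0,1$. Also $|\partial^\gamma u_\lambda|\le C_\gamma\lambda^{|\gamma|-1}$ for $\gamma\ne0$. The first estimate of Lemma~\ref{phase} and the chain rule give, for $i=0,1$,
\[
\|G^{(i)}(u)-\theta G_<^{(i)}(u_\lambda)\|_{(1)}\le C(\lambda^{i-1-\sigma}+\lambda^{-s-1/8}),\qquad
\big|\partial^\gamma\big(\theta G^{(i)}_<(u_\lambda)\big)\big|\le C_\gamma\lambda^{|\gamma|}.
\]
All these functions are supported in $|y|\le y_1$, so Lemma~\ref{spaces}(e) yields (ii).

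{\it Step 4: proof of (iii).} Fix $\Lambda$ and take $\lambda=\Lambda^{1-1/(16s)}$. The block $\Lambda$ belongs to $\alpha_>$. By \eqref{almost} and \eqref{blocks},
\[
\|(\CM G_>'-\alpha)_{[\Lambda]}\|_{\ell^2}\le C(\Lambda^{-1/2}+\lambda^{-1})\lambda^{-\sigma}\le C\Lambda^{9/16-s}.
\]
Next let $E=\theta\,(\theta a)_\lambda\,G_<'(u_\lambda)$. Then
\[
\|\partial_y(aG_<'(u)-E)\|_{(1)}\le C\lambda^{1-s},\qquad |\partial_y^jE|\le C_j\lambda^j .
\]
We apply \eqref{mom} to the difference with one derivative, and to $E$ with $j\geq16s^2$ derivatives:
\[
\|(\CM G_<')_{[\Lambda]}\|_{\ell^2}\le C\Lambda^{-1/2}\lambda^{1-s}+C_j\Lambda^{1/2}(\lambda/\Lambda)^j\le C\Lambda^{9/16-s}.\qedhere
\]
\end{proof}

\subsection{The fixed point equation}

Given $(u,\alpha,\rho,p)$, we first compute
\begin{gather*}
r=y+\e^2\rho,\qquad R=r/y,\qquad\mu=1-2\e^2yp/R,\qquad\Omega^2=r_+r_-/\mu,\\
a=\Omega^2r,\qquad G=S_{u,a}\alpha,\end{gather*}
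and $W$ from \eqref{scal}. We then define, in this order,
\begin{equation}\label{map}
\begin{aligned}
A_\pm&=\frac{R^2}4\Big(\frac{\mu(\e u_\pm)^2}{r_\pm}+2Wr_\pm\Big),\qquad
\tilde p=\frac1{2y^2}\int_0^yz^2(A_++A_-)\,dz,\\
P&=\Omega^2(2\tilde p/R^2-rW),\qquad\tilde\rho=\CT P,\\
N&=\mu^{-1}(\tilde\rho_++\tilde\rho_-+\e^2\rho_+\rho_-+2y\tilde p/R),\\
F_0&=-Nru-\e^2Pu-aH'(u),\qquad F=F_0-aG'(u),\\
\tilde\alpha&=\alpha+\ell F,\qquad v=R^{-1}\big(y^{-1}\CG F+\CK F^{(1)}\cos\tau\big).
\end{aligned}
\end{equation}
These formulas preserve the symmetries. Note that $\e u_\pm=\e u_y\pm\omega u_\tau$ contains no negative power of $\e$.

Suppose that $(v,\tilde\alpha,\tilde\rho,\tilde p)=(u,\alpha,\rho,p)$. Since $\Theta_\pm=\e^2y^2A_\pm$ and $r_{+-}=\e^2P$, the first and third equations of \eqref{red} hold. Moreover $\Omega^2=1+\e^2N$ and $\ell F=0$, so $\CL(ru)=F$. This is the second equation of \eqref{red}.

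\begin{lemma}\label{bounds}
Let $s\ge k_0+3$. Assume that $(u,a)$ is admissible, that $r_\pm,\mu\ge1/2$, and that
\begin{equation}\label{level}
\|w_1u\|_{s+1/8}+|\alpha|_{s-5/8}+\e[\rho]_s+\e\|\jy^2p\|^*_s+\|H\|_{C^{\lfloor s\rfloor+4}(I)}\le C_0 .
\end{equation}
Then, with $C=C(s,C_0)$,
\[
[\tilde\rho]_s+\|\jy^2\tilde p\|_s^*+\|wF\|^*_{s-11/16}+\|w_1v\|_{s+3/16}+|\tilde\alpha|_{s-9/16}\le C .
\]
\end{lemma}

\begin{proof}
We have $R\ge1/2$. By Lemma~\ref{metric}(ii) and the algebra properties, $R^{\pm1}$ are bounded in $B^{s+1/2}$, while $\mu^{\pm1}$, $\Omega^2$ and $a/\jy$ are bounded in $\|\cdot\|_s^*$. Each of $H(u)$ and $H'(u)$ is $u$ times a smooth function of $u$. Together with Lemma~\ref{control}(ii), this bounds $\|wW\|_s$ and $\|wA_\pm\|_{s-1}$. Lemma~\ref{metric} and \eqref{map} then bound, in turn,
\[
\|\jy^2\tilde p\|_s^*,\qquad\|\jy^2P\|_s^*,\qquad[\tilde\rho]_s,\qquad\|N\|_s^*,\qquad\|wF_0\|_s^* .
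\]
Lemma~\ref{control}(ii) gives the bound for $F$. Lemma~\ref{proj} gives the bound for $v$, since $-\frac{11}{16}+\frac78=\frac3{16}$. Finally, we apply Lemmas~\ref{proj} and \ref{control}(iii) to $\tilde\alpha=\ell F_0+(\alpha-\ell(aG'(u)))$.
\end{proof}

We next identify the decoupled problem. If $u=q(y)\cos\tau$ and $\e=0$, then $A_\pm=q^2/4$ and $\overline P=2p_q-yq^2/4$, where $p_q=\frac14y^{-2}\int_0^yz^2q^2\,dz$. In view of Lemma~\ref{metric}(iii) we put
\[
N_q=2yp_q-2\int_y^\infty\Big(2p_q-\frac{zq^2}4\Big)dz,\qquad \CH(q)=-\CK(N_q\,yq).
\]
One finds $N_q'=2p_q$ and $N_q(\infty)=0$. As radial functions on $\RR^3$, therefore,
\[
N_q=-\frac1{8\pi}|\cdot|^{-1}*q^2,\qquad\CH(q)=-(1-\Delta)^{-1}(N_qq),
\]
and \eqref{choq} reads $\CH(Q)=Q$.

Let $\mathcal Z$ be the space of even functions $q(y)$ with norm $\|w_1q\|_{s+1/8}$. Since $\|\jy N_q\|_s\le C\|q\|_{\mathcal Z}^2$, Lemma~\ref{proj} shows that $\CH$ is a bounded cubic map from $\mathcal Z$ to $(\jy w_1)^{-1}B^{s+7/8}$. The gain in decay and regularity makes $\CA=\CH'(Q)$ compact on $\mathcal Z$. The kernel of $1-\CA$ consists of radial $L^2$ solutions of the linearization of \eqref{choq}, and is trivial. By the Fredholm alternative, $1-\CA$ is invertible.

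Writing $q=u^{(1)}$, we define $\Psi(u,\alpha,\rho,p)=(\tilde u,\tilde\alpha,\tilde\rho,\tilde p)$, where
\[
\tilde u=\tilde q\cos\tau+v^\perp,\qquad\tilde q=q-(1-\CA)^{-1}(q-v^{(1)}).
\]
At a fixed point of $\Psi$ we have $v=u$, so that \eqref{red} holds.

\subsection{Existence by the Schauder--Tychonoff theorem}

Fix $s=3k+k_0+3$ and $l(k)=s+4$. For $0<\eta\le1\le C_1$ let $\mathcal B$ be the convex set of quadruples with the required symmetries and with
\[
\|q-Q\|_{\mathcal Z}\le\eta,\qquad\|w_1u^\perp\|_{s+1/8}+|\alpha|_{s-5/8}\le\eta^2,\qquad[\rho]_s+\|\jy^2p\|^*_s\le C_1 .
\]
Assume $\|H\|_{C^{s+4}(I)}\le\eta^2$ and $\e C_1^2\le1$. For small $\eta$ and $\e$, the hypotheses of Lemma~\ref{bounds} hold on $\mathcal B$, with $C_0$ independent of $\eta,C_1,\e$. We take for $C_1$ the constant of that lemma. Then $(\tilde\rho,\tilde p)$ satisfies the last condition defining $\mathcal B$. From \eqref{gain}, Lemma~\ref{proj} and $\|R^{-1}-1\|_{s+1/2}\le C\e$ we get
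\begin{equation}\label{inv1}
\|w_1\tilde u^\perp\|_{s+1/8}+|\tilde\alpha|_{s-5/8}\le C\e^{1/16}.
\end{equation}

For the first harmonic we compare each step of \eqref{map} with the decoupled problem. We have $\|w(A_\pm-q^2/4)\|_{s-1}\le C(\eta^2+\e)$, and then, by Lemma~\ref{metric},
\begin{gather*}
\|\jy^2(\tilde p-p_q)\|_s^*+\big\|\jy^2\big(P-2p_q+\tfrac12yq^2\cos^2\tau\big)\big\|_s^*\le C(\eta^2+\e),\\
\|N-N_q\|^*_{s-1/2}\le C(\eta^2+\e^{1/2}).
\end{gather*}
The terms of $F$ with $H'$ and $G'$ are $O(\eta^2)$. Hence
\[
\|w(F^{(1)}+N_q\,yq)\|^*_{s-11/16}\le C(\eta^2+\e^{1/2}),
\]
and Lemma~\ref{proj} gives the same bound for $\|v^{(1)}-\CH(q)\|_{\mathcal Z}$. Since
\[
\tilde q-Q=(1-\CA)^{-1}\big[v^{(1)}-\CH(Q)-\CA(q-Q)\big],
\]
we conclude that
\begin{equation}\label{inv2}
\|\tilde q-Q\|_{\mathcal Z}\le C(\eta^2+\e^{1/2}).
\end{equation}
We choose first $\eta$ and then $\e(k)$ small, and set $\eta(k)=\eta^2$. By \eqref{inv1} and \eqref{inv2}, $\Psi(\mathcal B)\subset\mathcal B$.

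Give $\mathcal B$ the topology of locally uniform convergence of $u,\rho,p$ and coordinatewise convergence of $\alpha$. By Lemma~\ref{spaces}(b), $\mathcal B$ is compact, and along a convergent sequence $u,\rho_\pm,R,p$ converge in $C^{k_0}_{loc}$. Then $G$ converges in $C^3$. The weights allow us to pass to the limit, by dominated convergence, in the integrals defining $\tilde p$, $\CT_\pm$, $\ell_n$, $\CK$, $\CA$ and each harmonic of $\CG$. As $1-\CA$ is injective, every limit point of the images is the image of the limit. Thus $\Psi$ is continuous, and it has a fixed point by the Schauder--Tychonoff theorem.

At this fixed point, Lemma~\ref{control}(i) and \eqref{gain} give $\|G\|_{C^k}\le C\e^{s-k-2}\le\e^{2k}$ for small $\e$. The other three inequalities in Theorem~\ref{one} follow from the definition of $\mathcal B$.

\subsection{Concluding the proof of Theorem~\ref{one}}

It remains to prove smoothness. Now $\e$ is fixed, and constants may depend on it. Suppose that the fixed point satisfies \eqref{level} for some $s$ and $C_0$. We show that it does so for $s'=s+1/16$.

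For $u=v$ and $\alpha=\tilde\alpha$ this is contained in Lemma~\ref{bounds}. Lemma~\ref{control}(ii) then gives $wW\in B^{s'}$.

For $p$ we use Lemma~\ref{geom}(i), which supplies the missing derivative: $2\partial_Tp=A_+-A_-$. Since $wA_\pm\in B^{s-1}$, we get $\jy^2p\in B^s$ and $\mu\in B^s$. Hence $wA_\pm\in B^{s'-1}$. The same identity and Lemma~\ref{metric}(i) now give $\jy^2p\in B^{s'}$.

For $\rho$ we write the first equation of \eqref{red} as
\[
r_{+-}=r_+r_-f,\qquad f=\e^2\mu^{-1}(2p/R^2-rW)\in\jy^{-2}B^{s'} .
\]
Thus $D_-\log r_+=E$, where $E=r_-f$. Let $\CT_0$ be defined like $\CT_+$, but without the factor $\mathrm{sgn}(z)$, so that $D_-\CT_0=0$. On each integral line of $D_-$, the limits of $r_+=1+\e^2\CT_+P$ at the two ends add up to $2$. Therefore
\[
r_+=\frac{\exp(\CT_+E)}{\cosh(\CT_0E)} .
\]
Both $E$ and $D_+E=r_+r_-f^2+r_-D_+f$ lie in $\jy^{-2}B^{s'-1}$, and $E\in B_\infty^{s'-1}$. It follows that $\CT_+E$, $\CT_0E$ and their $D_\pm$ derivatives lie in $B_\infty^{s'-1}$. So $r_+\in B_\infty^{s'}$, and by symmetry $r_-\in B^{s'}_\infty$.

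Iterating, we reach every $s$. Each step is quantitative, and reaching $s=j+3$ uses at most $j+7$ derivatives of $H$. At that level \eqref{level} bounds $\mathcal E_j$ and $\|G\|_{C^j}$. \qed

\section{Proof of Theorem~\ref{main}}\label{Sseq}

We apply Theorem~\ref{one} at a sequence of scales. A solution is affected by the corrections made at smaller amplitudes, but not by those made at larger ones.

Choose integers $k_1\ge\max(k,2)$ and $k_{j+1}\ge\max(l(k_j),k_j+8)$. By \eqref{Vass}, the functions
\[
H_\e(u)=\e^{-6}\big(V_0(\e^2u)-\tfrac12\e^4u^2\big)
\]
tend to zero in every $C^l(I)$ as $\e\to0$. We can therefore choose $\e_j\le\e(k_j)$ successively, so that
\begin{gather*}
\|H_{\e_j}\|_{C^{l(k_j)}(I)}\le\eta(k_j)/2,\qquad (1+C(k_j))\,\e_j\le1/j,\\
4\e_{j+1}^6\le\eta(k_j)\,\e_j^6,\qquad 2Q(0)\,\e_{j+1}^2<\e_j^2\min J,
\end{gather*}
and also $2\e_1^6<\delta$ and $2Q(0)\e_1^2<\delta$.

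Fix $n$ and put $\Gamma_{n+1}^n=0$. For $j=n,n-1,\dots,1$ apply Theorem~\ref{one} with $k_j$, $\e_j$ and
\[
H(u)=H_{\e_j}(u)+\e_j^{-6}\,\Gamma_{j+1}^n(\e_j^2u).
\]
Call the result $G_j^n,u_j^n,\rho_j^n,p_j^n$, and set
\[
\Gamma_j^n(\phi)=\Gamma_{j+1}^n(\phi)+\e_j^6\,G_j^n(\phi/\e_j^2).
\]
The last term has $C^{k_j}$ norm at most $\e_j^6$. By downward induction $\|\Gamma_j^n\|_{C^{k_j}}\le2\e_j^6$, and so $H$ satisfies the hypothesis of Theorem~\ref{one} at every step. The terms with indices smaller than $j$ vanish on $\e_j^2I$. In view of \eqref{Vscaled}, all $n$ solutions thus belong to the single potential $V_0+\Gamma_1^n$.

We now let $n\to\infty$. By the last assertion of Theorem~\ref{one}, if $\Gamma_{j+1}^n$ is bounded in $C^{l+7}$ uniformly in $n$, then $\Gamma_j^n$ is bounded in $C^l$. Hence $\Gamma_j^n$ is bounded in $C^{k_i-7(i-j)}$ for every $i\ge j$. Since $k_i-7i\to\infty$, it is bounded in every $C^l$. The norms $\mathcal E_l$ of $(u_j^n,\rho_j^n,p_j^n)$ are then bounded as well. Along a diagonal subsequence all these functions converge in $C^\infty_{loc}$.

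The limit $\Gamma$ of $\Gamma_1^n$ is smooth, even and compactly supported in $(-\delta,\delta)$, and $\|\Gamma\|_{C^k}<\delta$. It vanishes on the intervals $(\e_{j+1}^2\max J,\e_j^2\min J)$, and hence to infinite order at $0$. For each $j$ the limit $(u_j,\rho_j,p_j)$ solves \eqref{red} with $\hat V=\e_j^{-2}(V_0+\Gamma)$. It keeps the symmetries and the bounds of Theorem~\ref{one}. In particular $u_j(0,0)\ge Q(0)/2$.

Lemma~\ref{geom}(ii) applies with $T_0=\pi\e_j/\sqrt{1-\e_j^2}$. Multiplying the metric by $\e_j^{-2}$ and the coordinates by $\e_j^{-1}$, we obtain an oscillaton $(g_j,\phi_j)$ for $V_0+\Gamma$. Its mass is
\[
M_j=\e_j\lim_{y\to\infty}y^2p_j\le C(k_j)\,\e_j\le1/j .
\]
It is positive, because $|H''+G''|\le2$ on $I$ gives $W\ge u^2/4$, and hence $A_\pm\ge u^2/64$. Finally, $\phi_j$, $\mu-1$, $r_\pm-1$ and $\int\sup_T|\beta|\,dy$ are all $O\big((1+C(k_j))^2\e_j^2\big)$, with an absolute constant. By Lemma~\ref{geom}(iii), the periods tend to $2\pi$ and $g_j$ tends uniformly to the Minkowski metric. \qed

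\appendix
\section{Appendix}

\subsection{Proof of Lemma~\ref{spaces}}

Let $\|\cdot\|$ be either base norm. It is translation invariant and satisfies $\|EF\|\le\|E\|_{L^\infty}\|F\|$. The inequalities
\[
\|F-F_\lambda\|\le C_j\lambda^{-j}\|\nabla^jF\|,\qquad\|\partial^\gamma F_\lambda\|\le C_\gamma\lambda^{|\gamma|}\|F\|
\]
therefore hold. They give the interpolation and lifting statements in (a) exactly as for the usual Besov spaces \cite[Chapter 6]{BL}. In particular, for any integer $j>s$, a function $F$ belongs to the space of order $s$ if and only if it is a dyadic sum $\sum F^\lambda$ with
\begin{equation}\label{pieces}
\|\partial^\gamma F^\lambda\|\le C\lambda^{|\gamma|-s},\qquad|\gamma|\le j .
\end{equation}
One may take $F^1=F_1$ and $F^\lambda=F_\lambda-F_{\lambda/2}$. These pieces keep the parities of $F$ and satisfy \eqref{pieces} for all $\gamma$. The statement about multipliers is Plancherel's theorem.

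Part (b) follows from Bernstein's inequality $\|F^\lambda\|_{L^\infty}\le C\lambda^{3/2}\|F^\lambda\|_{(1)}$, the Arzel\`a--Ascoli theorem and Fatou's lemma.

For (c) we use Meyer's argument \cite{Mey}. We have $h(F_\lambda)-h(F_{\lambda/2})=m_\lambda F^\lambda$, where
\[
m_\lambda=\int_0^1h'(F_{\lambda/2}+zF^\lambda)\,dz,\qquad|\partial^\gamma m_\lambda|\le C\lambda^{|\gamma|}\quad\text{for }|\gamma|\le\lfloor s\rfloor+1 .
\]
So these differences satisfy \eqref{pieces}. Products are covered by taking $F$ vector valued. Part (d) follows from $\|F\|_{(\infty)}\le\|F\|_{(1)}+\|\partial_yF\|_{(1)}$, from (c) and from the chain rule.

For (e), given $\Lambda\ge1$, take $E$ corresponding to $\lambda=\Lambda^{s'/s}$. For large $j$,
\[
\|F-F_\Lambda\|_{(1)}\le C\lambda^{-s}+C_j(\lambda/\Lambda)^j\le C\Lambda^{-s'} .
\]

For (f), decompose $\psi$ into odd pieces. For $|y|\le1/\lambda$ write $\psi^\lambda/y=\int_0^1(\partial_y\psi^\lambda)(\tau,zy)\,dz$, and for $|y|\ge1/\lambda$ use Leibniz's rule. If $\|\psi\|_{s,\infty}\le1$, this gives
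\[
\|\partial^\gamma(\jy\psi^\lambda/y)(\cdot,y)\|_{L^2(\TT)}\le C\lambda^{|\gamma|-s}\big(1+\min(\lambda,|y|^{-1})\big).
\]
Integration over a unit interval costs a factor $\log2\lambda$, so \eqref{pieces} holds with any $s'<s$. \qed

\subsection{Proof of Lemma~\ref{phase}}

First let $u=Q\cos\tau$ and $c\in J$. The set $\{u=c\}$ is a closed curve in $|\tau|<\pi/2$. On it, $\partial_\tau u$ vanishes only at $(0,\pm Y(c))$, where $\partial_yu\ne0$. So $c$ is a regular value, and these two points are the only critical points of $y$ on the curve. Near the upper one,
\[
y=Y(c/\cos\tau)=Y(c)+\tfrac12cY'(c)\tau^2+O(\tau^4),\qquad Y'(c)<0,
\]
so both are nondegenerate.

By compactness and the implicit function theorem, these properties persist uniformly for admissible $u$ and for the phase $y+\sigma\tau$ with $|\sigma|$ small. The coarea formula then gives $\|h(u)\|_{(1)}\le C\|h\|_{L^2}$. The critical points are exchanged by $(\tau,y)\mapsto-(\tau,y)$. Let $\varphi_0(c,\sigma)$ be the maximum of the phase on $\{u=c\}$. It is $C^1$-close to $Y(c)$, and it is even in $\sigma$ because $u$ is even in $\tau$.

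Put $\sigma_n=n/\kappa_n\le2\e$. By the symmetries and the coarea formula,
\[
(\CM h)_n=\int_Jh(c)\Big[2\kappa_n^{1/2}\int_{u=c}\sin\big(\kappa_n(y+\sigma_n\tau)\big)\frac{a\,dl}{|\nabla u|}\Big]dc .
\]
We apply the method of stationary phase \cite[Theorems 7.7.1 and 7.7.5]{Hor}. Its error bounds involve only a fixed number of derivatives, so they are uniform when $k_0$ is large. The two critical points contribute equally, and the bracket equals
\[
b_0(c,\sigma_n)\sin\big(\kappa_n\varphi_0(c,\sigma_n)-\pi/4\big)+O(\kappa_n^{-1}).
\]
Here $b_0=4\sqrt{2\pi}\,a\,|\nabla u|^{-1}|\partial_l^2(y+\sigma\tau)|^{-1/2}$, evaluated at the maximum point, where $a$ is close to $Y(c)>0$. The functions $b_0,\varphi_0$ are bounded in $C^3$ and depend continuously on $(u,a)$.

It remains to remove the dependence on $\sigma_n$. Set $b=b_0(\cdot,\e/\omega)$ and $\Phi=\varphi_0(\cdot,\e/\omega)$. We have $|\sigma_n-\e/\omega|\le C\e/n^2$, so $b_0(\cdot,\sigma_n)=b+O(\kappa_n^{-1})$. Evenness gives $|\partial_\sigma\varphi_0|\le C|\sigma|$, and therefore
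\[
\kappa_n|\varphi_0(c,\sigma_n)-\Phi(c)|\le C\,\frac n\e\cdot\e\cdot\frac\e{n^2}\le\frac C{\kappa_n}.
\]
This completes the proof. \qed

\end{document}
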